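\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\wt}{wt}
\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bG}{\mathbb G}
\newcommand{\bN}{\mathbb N}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}

\title{Compact moduli of plane curves\\ of degree divisible by three}
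\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe Hacking's compactification $\cM_d$ of the moduli space of plane curves when $d$ is divisible by $3$. Locally, and up to smooth factors, $\cM_d$ is a union of three explicit toric varieties. In particular its normalisation has toric singularities. We also classify the semi log canonical degenerations of the plane with ample anticanonical class, and show that those occurring in degree $d$ are exactly the ones whose points have index at most $d/3$.
\end{abstract}

\section{Introduction}

Let $\cM_d$ be Hacking's compactification \cite{Ha} of the moduli space of smooth plane curves of degree $d\ge4$. It parametrises \emph{stable pairs}. These are degenerations $(X,D)$ of the plane with a curve such that $-K_X$ is ample, $dK_X+3D\sim0$, and $(X,(\frac3d+\epsilon)D)$ is semi log canonical (slc). When $3\nmid d$, Hacking proved that the stack $\cM_d$ is smooth and described the surfaces $X$, which have at most two components. When $3\mid d$, elliptic cones and surfaces with many components appear. Their deformations can be obstructed, and $\cM_d$ is defined as the closure of the locus of planes in the deformation space.

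Several results are known in these degrees. Alexeev, Engel and Thompson \cite{AET} treated $d=6$ using K3 surfaces. They described the stable pairs and identified the normalisation of the coarse space with a semitoric compactification. For every $d$, the authors of \cite{ABB} mapped the seminormalisation of $\cM_d$ to a moduli space of Calabi--Yau pairs and described the pairs up to S-equivalence; see \cite{BL} for other surfaces. This relation identifies all pairs whose surface has more than two components. The log terminal surfaces were classified in \cite{HP}, and \cite{Or} restricts the components of slc degenerations of del Pezzo surfaces. To our knowledge, neither the singularities of $\cM_d$ nor the list of surfaces was known for any multiple of $3$ greater than $6$.

In this paper we determine both for every $d=3e$. We construct a rational surface $Y$ with an anticanonical cycle $\sum B_i$ indexed by the Farey fractions of order $e$ modulo $9$. Its other negative curves $E_\alpha$ are indexed by certain fractions $\alpha$ whose denominators are Markov numbers. Let
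$$Q=\langle\, B_i,\ B_\alpha+E_\alpha\,\rangle\subset\Pic Y$$
be the monoid generated by the indicated classes, and let $W_e$ be the union of three copies of $\Spec\bC[Q]$ glued along a divisor (Definition~\ref{defn-W}). Our main result is that \emph{the stack $\cM_{3e}$ has exactly the same singularities as $W_e$, up to smooth factors} (Theorem~\ref{thm-main}). This describes $\cM_d$ itself, before normalisation. It follows that the normalisation of $\cM_d$ has toric singularities for all $d$. It also follows that Hacking's hypothesis is necessary for smoothness: if $3\mid d$, then $\cM_d$ is not normal and its normalisation has non-quotient singularities.

The simplest model is $W_1$, which governs the Gorenstein surfaces. One of its components is defined in $\bA^{12}$, with coordinates $t_0,\dots,t_8,s_0,s_3,s_6$, by
$$\operatorname{rank}\begin{pmatrix}s_3t_2&s_0t_8&s_6t_5\\ s_6t_7&s_3t_4&s_0t_1\end{pmatrix}\le1 .$$
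The other two are obtained by shifting the subscripts modulo $9$. The origin corresponds to a cycle of nine planes through a point.

The surfaces are described as follows. Cut the circle $\bR/9\bZ$ at finitely many rational points and form the triangle over each interval. Shear these triangles along at most three rays, taken from a Markov triple, and glue the toric surfaces of the resulting convex polygons. Then smooth some of the corners created by the shears. \emph{Apart from elliptic cones, this gives all slc degenerations of the plane with $-K_X$ ample} (Definition~\ref{defn-adm} and Theorem~\ref{thm-class}). \emph{Such a surface occurs in degree $d=3e$ if and only if each of its points has index at most $e$} (Theorem~\ref{thm-index}). The bound in \cite[Theorem~4.5]{Ha} was $d$.

The proof replaces $D$ by an anticanonical curve and degenerates $X$ to the cone over that curve, following Pinkham \cite{Pi}. Reduction to anticanonical curves, regarded as orbifolds, is also used in \cite{ABB}, and we rely on a theorem of that paper for their existence. The deformation space of the most degenerate cone carries a large torus action, and we determine its smoothing components from the points corresponding to the surfaces $\bP(a^2,b^2,c^2)$. The surface $Y$ and the monoid $Q$ were suggested by the mirror families of \cite{GHK} and the secondary fan of \cite{HKY}, but we do not use those constructions.

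The paper is arranged as follows. Section~\ref{model} constructs $W_e$. Section~\ref{pairs} introduces anticanonical pairs and the glued toric surfaces. In Section~\ref{cones} we set up the deformation space of a cone, and in Section~\ref{components} we compute its smoothing components. Section~\ref{surfaces} classifies the surfaces, Section~\ref{moduli} proves the results on $\cM_d$, and Section~\ref{examples} gives examples. We work over $\bC$.

\section{The local model}\label{model}

We construct the surface $Y$, find its negative curves, and define $W_e$.

\begin{notn}
Fix $e\ge1$. Let $\cF_e\subset\bQ/9\bZ$ be the set of fractions with denominator at most $e$. It has $n=9\sum_{k\le e}\varphi(k)$ elements, where $\varphi$ is Euler's function. We list them in cyclic order as $p_i/r_i$, in lowest terms. A fraction and its position $i$ are used interchangeably as subscripts; Greek and numerical subscripts always denote fractions. Lifting to $\bQ$, put $v_i=(r_i,p_i)$. The standard properties of Farey fractions give
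$$\det(v_i,v_{i+1})=1,\qquad r_i+r_{i+1}>e,\qquad v_{i-1}+v_{i+1}=b_iv_i$$
for integers $b_i\ge1$. We write $\delta_i$ for the standard basis of $\bZ^n$.
\end{notn}

Take the smooth toric surface whose rays pass through the nine boundary lattice points of the triangle with vertices $(-1,-1)$, $(2,-1)$, $(-1,2)$. Label the rays by $\bZ/9\bZ$ so that the vertices are $0,3,6$. Let $Y_1$ be the blowup at a general point of each of the curves $0,3,6$. Obtain $Y_e$ from $Y_{e-1}$ by blowing up one node of the boundary for each fraction of denominator $e$, namely the node between its two neighbours. Then $Y=Y_e$ has Picard number $n+1$ and an anticanonical cycle $B=\sum B_i$ with $B_i^2=-b_i$. The divisor $F=\sum r_iB_i$ is orthogonal to every $B_i$. Define
$$\wt\colon\Pic Y\to\bZ^n,\qquad \wt G=\sum(G\cdot B_i)\delta_i .$$

\begin{lem}\label{lem-wt}
The $B_i$ are linearly independent and $\ker(\wt)=\bZ F$. If $\wt G$ and $\wt G'$ are positive multiples of $\delta_\xi$ and $\delta_{\xi+x}$, where $0\le x<9$, then
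\begin{equation}\label{eq-dist}
\Big(\frac{G}{G\cdot F}-\frac{G'}{G'\cdot F}\Big)^2=-\frac{x(9-x)}9 .
\end{equation}
\end{lem}
\begin{proof}
The intersection matrix of the $B_i$ is negative semidefinite with kernel spanned by $(r_i)$. The class $F$ is primitive, since it has degree $1$ on the first three exceptional curves. This gives the first statement.

The difference in \eqref{eq-dist} is orthogonal to $F$. So it equals $\sum r_iu(p_i/r_i)B_i$ for a continuous function $u$ on $\bR/9\bZ$ which is affine between points of $\cF_e$. Its degree on $r_iB_i$ is the jump of $u'$ at $p_i/r_i$. Thus $u'$ jumps by $1$ at $\xi$ and by $-1$ at $\xi+x$, and the square is $u(\xi)-u(\xi+x)=-x(9-x)/9$.
\end{proof}

\begin{defn}
\emph{Exceptional pairs} of rational numbers are defined recursively. Each $(3k,3k+3)$ with $k\in\bZ$ is one. If $(\alpha,\beta)$ is one, with denominators $a$ and $b$, put
$$\gamma=\frac{a^2\alpha+b^2\beta}{a^2+b^2};$$
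then $(\alpha,\gamma)$ and $(\gamma,\beta)$ are exceptional pairs. We call $\alpha$ and $\beta$ the \emph{parents} of $\gamma$. The \emph{exceptional triples} are the subsets $\{0,3,6\}$ and $\{\alpha,\gamma,\beta\}$ of $\bQ/9\bZ$. Their members are the \emph{exceptional fractions}, and $\cE_e$ is the set of those lying in $\cF_e$.
\end{defn}

The first exceptional fractions are $0,\frac32,\frac65,\frac{15}{13},\frac{36}{29}$. Up to a factor of $3$, the exceptional fractions are the slopes of exceptional bundles on $\bP^2$ \cite{DL}, or the Markov fractions of \cite{Sp}.

\begin{lem}\label{lem-curves}
\begin{enumerate}
\item An exceptional fraction has numerator divisible by $3$, and its denominator exceeds those of its parents.
\item For each $\alpha\in\cE_e$ there is a $(-1)$-curve $E_\alpha\subset Y$ with $\wt E_\alpha=\delta_\alpha$. There are no other negative curves outside $B$.
\item A set of curves $E_\alpha$ is pairwise disjoint if and only if its indices lie in an exceptional triple $\tau\subset\cE_e$. Contracting the curves of $\tau$ gives a toric surface $\bar Y_\tau$ whose boundary is the image of $B$.
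\end{enumerate}
\end{lem}
\begin{proof}
A $(-1)$-curve outside $B$ misses the nodes of $B$, so we may increase $e$ freely. We construct the $E_\alpha$ and $\bar Y_\tau$ by induction, starting from $\{0,3,6\}$. Let $(\alpha,\beta)$ be an exceptional pair. Suppose $\bar Y_\tau$ has been constructed for $\tau=\{\alpha,\beta,\eta\}$, where $\eta\notin[\alpha,\beta]$ and the denominators $a,b,c$ satisfy $c\le\max(a,b)$. Let $\bar v_i$ be the primitive generators of its rays. The class $F+aE_\alpha+bE_\beta+cE_\eta$ descends to $\bar Y_\tau$, and its degrees on the boundary curves give
$$a\bar v_\alpha+b\bar v_\beta+c\bar v_\eta=0.$$
On $[\alpha,\beta]$ the $\bar v_i$ and the $v_i$ satisfy the same recursion, so we may identify them there. Then $-\bar v_\eta=(av_\alpha+bv_\beta)/c$ is primitive of slope $\gamma$, so it equals $v_\gamma$. This proves (1) for $\gamma$, as $3\nmid c$. The opposite rays $\bar v_\eta$ and $\bar v_\gamma$ define a ruling of $\bar Y_\tau$. Let $E_\gamma$ be the strict transform of the fibre through the image of $E_\eta$. Contracting $E_\alpha,E_\gamma,E_\beta$ gives a surface of Picard number $n-2$ with an anticanonical cycle of length $n$, which is toric \cite[2.7]{Fr}. This completes the induction.

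Let $E\not\subset B$ be a negative curve. Then $E\cdot B>0$ by Lemma~\ref{lem-wt}, so $E$ is a $(-1)$-curve and $\wt E=\delta_\xi$ for some $\xi$, of denominator $r$ say. If $\xi$ is exceptional then $E-E_\xi\in\bZ F$, and comparing squares gives $E=E_\xi$. Otherwise $\alpha<\xi<\beta$ for an exceptional pair with $\max(a,b)\ge r$, and by symmetry we may assume $b\ge r$. Put $x=\xi-\alpha$ and $y=\beta-\alpha$, so that $x<y\le3$. Since $E\cdot E_\alpha\ge0$ and $E_\alpha\cdot E_\beta=0$, formula \eqref{eq-dist} gives
$$\frac{x(9-x)}9\ge\frac1{a^2}+\frac1{r^2}\ge\frac1{a^2}+\frac1{b^2}=\frac{y(9-y)}9,$$
a contradiction. This proves (2).

Finally, take a disjoint set of curves, and let $\gamma$ be an index of largest denominator. We may assume that $\gamma$ has parents $\alpha,\beta$. By (1) no other index lies strictly between them. Suppose an index $\eta$ lies outside $[\alpha,\beta]$. The image of $E_\eta$ on $\bar Y_{\{\alpha,\gamma,\beta\}}$ gives a relation $\bar v_\eta+m\bar v_\alpha+m'\bar v_\beta=0$ with $m,m'\ge0$. This is impossible, because $\bar v_\eta$ lies in the strictly convex cone spanned by $\bar v_\alpha$ and $\bar v_\beta$.
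\end{proof}

Let $Q\subset\Pic Y$ be the monoid generated by the $B_i$ and the $B_\alpha+E_\alpha$, $\alpha\in\cE_e$. Decompositions like the one in the next lemma appear in \cite{EF}.

\begin{lem}\label{lem-Q}
Every effective class on $Y$ is a non-negative integral combination of the $B_i$ and of pairwise disjoint curves $E_\alpha$. The monoid $Q$ consists of the effective classes $G$ with $G\cdot E_\alpha\ge0$ for all $\alpha$. It contains every nef class.
\end{lem}
\begin{proof}
Write an effective class as $G=\sum a_iB_i+G'$ with $a_i\ge0$, $G'$ effective and $\sum a_i$ maximal. Then no member of $|G'|$ contains a $B_i$. If $G'$ is not supported on disjoint curves $E_\alpha$, there is a nef divisor $0<N\le G'$ which is either irreducible or of the form $E_\alpha+E_\beta$. Put $k=N\cdot B$. If $k=0$ then $N$ is equivalent to a multiple of $F$, a contradiction. Otherwise $N^2\ge\max(0,k-2)$ by adjunction, so $h^0(N)\ge\max(2,k)$ by Riemann--Roch. Some $B_i$ has $N\cdot B_i\le k/9$. Then $h^0(N|_{B_i})<h^0(N)$, so a member of $|N|$ contains $B_i$, again a contradiction.

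If $E_\alpha$ appears in $G'$ with multiplicity $m>0$, then $G\cdot E_\alpha=a_\alpha-m$. This gives the description of $Q$. Nef classes are effective by Riemann--Roch.
\end{proof}

\begin{defn}\label{defn-W}
The sets $\cE_e$, $\cE_e+1$ and $\cE_e+2$ are disjoint by Lemma~\ref{lem-curves}(1). Consider the affine space with coordinates $t_i$, for $i\in\cF_e$, and $s_{\alpha+j}$, for $\alpha\in\cE_e$ and $j=0,1,2$. Embed $W^0=\Spec\bC[Q]$ in it by letting $t_i$ and $s_\alpha$ be the monomials of $B_i$ and $B_\alpha+E_\alpha$, and putting $s_{\alpha+1}=s_{\alpha+2}=0$. Let $W^j$ be obtained from $W^0$ by translating all fractions by $j$. Define
$$W_e=W^0\cup W^1\cup W^2$$
with its reduced structure, and put $q=\prod t_i^{r_i}$.
\end{defn}

Each $W^j$ is a toric variety of dimension $n+1$, not assumed normal. Any two meet in the space $\bA^n$ with coordinates $t_i$.

\section{Anticanonical pairs}\label{pairs}

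We show that each degeneration of the plane carries a good anticanonical curve, and we construct the surfaces which appear in the classification. Deformations of surfaces and pairs are always $\bQ$-Gorenstein in the sense of \cite[Section~3]{Ha}.

\subsection{Existence}

\begin{defn}
A \emph{degenerate plane} is a projective slc surface $X$, with $-K_X$ ample, which admits a smoothing to $\bP^2$. An \emph{anticanonical pair} is a projective slc surface pair $(X,C)$ with $-K_X$ ample and $C\in|-K_X|$. Its \emph{ring} is $R=\bigoplus_{k\ge0}H^0(X,\cO_X(kC))$, and $w\in R_1$ denotes the section defining $C$.
\end{defn}

Anticanonical pairs form an algebraic stack $\cN$, locally of finite type and with affine diagonal (see \cite{AH} and \cite[Theorem~1.1]{ABB}).

\begin{lem}\label{lem-ring}
Deformations of an anticanonical pair $(X,C)$ are equivalent to graded deformations of the $\bC[w]$-algebra $R$. The forgetful map to deformations of $X$ is smooth.
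\end{lem}
\begin{proof}
Kodaira vanishing for slc varieties \cite[Theorem~1.7]{Fu} gives $H^i(\cO_X(kC))=0$ for $i>0$ and $k\ge0$. So $R$ deforms flatly with the pair, and sections of $-K_X$ extend to any deformation of $X$. Conversely, the canonical covering stack of $X$ is $[(\Spec R\setminus0)/\bG_m]$. A deformation of $R$ deforms this stack together with the Cartier divisor $(w=0)$, and so gives a deformation of the pair \cite[Proposition~3.7]{Ha}. The two constructions are mutually inverse.
\end{proof}

We use the following result. A Calabi--Yau surface pair is of \emph{Type III} if a dlt model of its normalisation has a zero-dimensional log canonical centre.

\begin{thm}[{\cite[Theorem~10.2]{ABB}}]\label{thm-ABB}
Consider the slc pairs $(X,\frac3dD)$, with $D$ ample and $K_X+\frac3dD\sim_\bQ0$, which are limits of planes with a smooth curve of degree $d$. Any two such pairs of Type III are S-equivalent. That is, they degenerate by test configurations to a common pair of this kind.
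\end{thm}

\begin{prop}\label{prop-compl}
Every degenerate plane $X$ underlies an anticanonical pair.
\end{prop}
\begin{proof}
The property passes to small deformations by Lemma~\ref{lem-ring}. If $X$ is normal, it is an elliptic cone or a deformation of a toric surface (\cite[Theorem~8.5]{Ha}, \cite[Corollary~1.2]{HP}). We take a general hyperplane section or the toric boundary.

Suppose $X$ is non-normal and semi log terminal. Then $X=X_1\cup X_2$, and the double curve $\Delta\cong\bP^1$ contains at most two points of index greater than $1$ \cite[Theorems~5.5, 6.5, 9.1]{Ha}. Choose two distinct points $p,p'\in\Delta$ including these. Sections of $-K_X|_\Delta$ extend to both components \cite[proof of Lemma~9.4]{Ha}. So there is $C\in|-K_X|$ whose different on $\Delta$ is $p+p'$. The pair $(X_i,\Delta+(1-\epsilon)C)$ is plt near $\Delta$ by inversion of adjunction, hence everywhere by the connectedness theorem \cite[Theorems~5.48, 5.50]{KM}. Thus $(X,C)$ is slc.

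In the remaining cases $X$ is of type C or D in \cite[Theorem~5.5]{Ha}. For $m$ divisible and $D\in|-mK_X|$ general, $(X,\frac1mD)$ is a Type III pair as in Theorem~\ref{thm-ABB}, with $d=3m$. So is $(\bP^2,(xyz=0))$. Let $(X',C')$ be a common degeneration. As it is a limit of the second pair, $C'$ is reduced and $K_{X'}+C'\sim0$ \cite[Lemma~2.7]{Ha}. Thus $(X',C')$ is an anticanonical pair, and $X$ is a small deformation of $X'$.
\end{proof}

\subsection{Surfaces glued from toric pieces}

Let $\Sigma$ and $A$ be disjoint subsets of $\cF_e$, with $A$ contained in an exceptional triple $\tau\subset\cE_e$. Put $\bar B_i=B_i+E_i$ and $\bar b_i=b_i-1$ for $i\in A$, and $\bar B_i=B_i$ and $\bar b_i=b_i$ otherwise.

The set $\Sigma$ cuts $\bR/9\bZ$ into closed intervals, which we call \emph{sectors}. Along each sector choose vectors $\bar v_i\in\bZ^2$ with
$$\det(\bar v_i,\bar v_{i+1})=1,\qquad \bar v_{i-1}+\bar v_{i+1}=\bar b_i\bar v_i .$$
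The \emph{angle} of the sector is the angle swept out by these vectors. It is less than $\pi$ exactly when the intersection matrix of the $\bar B_i$ interior to the sector is negative definite. If the angle is at most $\pi$, then $0$ and the points $\bar v_i/r_i$ bound a convex polygon. Its non-zero vertices correspond to the ends of the sector and to the points of $A$ inside it.

\begin{defn}\label{defn-adm}
We call $(\Sigma,A)$ \emph{admissible} in the following cases.
\begin{enumerate}
\item[(A)] $\Sigma=\emptyset$ and $A=\tau$. Here the $\bar v_i$ generate the rays of $\bar Y_\tau$, and we use the triangle with vertices $\bar v_\alpha/r_\alpha$, $\alpha\in\tau$.
\item[(B)] $\Sigma$ is a pair of opposite rays of $\bar Y_\tau$ and $A=\tau\setminus\Sigma$. Thus this triangle is cut by a line through $0$.
\item[(C)] $\Sigma\ne\emptyset$ and every sector has angle less than $\pi$.
\end{enumerate}
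The surface $X(\Sigma,A)$ is obtained by glueing the toric surfaces of the polygons, in cyclic order, along the edges containing $0$. The other edges give a curve $C$.
\end{defn}

The surface does not change if $e$ is increased. The letters agree with the types of \cite[Theorem~5.5]{Ha}. In type A the surface is $\bP(a^2,b^2,c^2)$, where $a,b,c$ are the denominators of $\tau$. In type C with one sector, two edges of the same polygon are glued. Note that $(\Sigma,\emptyset)$ is of type C whenever $\Sigma\neq\emptyset$.

For a lattice point $v=a\bar v_i+b\bar v_{i+1}$ with $a,b\ge0$, put $\omega(v)=a\delta_i+b\delta_{i+1}$ and $\deg v=ar_i+br_{i+1}$. The ring of a polygon is the free $\bC[w]$-module on monomials $z^v$ of degree $\deg v$. The ring $R(\Sigma,A)$ of $X(\Sigma,A)$ consists of the tuples of elements of these rings which agree on common edges. In particular, with $x_i$ denoting the generator on the $i$th ray,
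$$R(\cF_e,\emptyset)=R^0[w],\qquad R^0=\bC[x_i]/(x_ix_j\mid j\ne i,i\pm1),\qquad \deg x_i=r_i .$$
This is the ring of an anticanonical pair with $K^2=\sum1/r_ir_{i+1}=9$. The identity component of its automorphism group is $T=\bG_m^n$, acting on $x_i$ with weight $\delta_i$.

In types A and C, Mumford's construction degenerates $X(\Sigma,A)$ to this pair. Let $Z(\Sigma,A)$ be the affine toric variety of the monoid generated by the $\wt\bar B_i$, $i\notin\Sigma$, and denote its monomials by $y^\chi$. The function $\omega$ bends by $\wt\bar B_i$ along $\bar v_i$. Hence the rule
\begin{equation}\label{eq-mumford}
z^vz^{v'}=y^{\omega(v)+\omega(v')-\omega(v+v')}\,w^{\deg v+\deg v'-\deg(v+v')}\,z^{v+v'}
\end{equation}
on each sector defines a flat $T$-equivariant family over $Z(\Sigma,A)$. Its fibres at $y=1$ and $y=0$ are $R(\Sigma,A)$ and $R^0[w]$. Some one-parameter subgroup of $T$ contracts the base to $0$: in type C the generators are linearly independent, and in type A we use an ample divisor on $\bar Y_\tau$. A surface of type B is the fibre of the family for $(\emptyset,\tau)$ over the orbit on which exactly the generators with $i\in\Sigma$ vanish. By Lemma~\ref{lem-ring}, all these surfaces give anticanonical pairs.

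At the \emph{corner} given by $\alpha\in A$, of denominator $r$, the surface has the form
$$(xy=w^r)\subset\tfrac1r(a,-a,1),\qquad C=(w=0).$$
This is a singularity $\frac1{r^2}(1,ra'-1)$, or a smooth point if $r=1$. The versal deformation of this germ of a pair is $xy=w^r+t$. The logarithmic tangent sheaf of each toric component is trivial, so it has no higher cohomology. Thus each component, with its boundary, has a torus equivariant deformation which induces the versal deformations at its corners and is locally trivial elsewhere. The glued curves are unchanged, so we can glue as before. We obtain the \emph{corner deformation} of $X(\Sigma,A)$, over the germ $(\bA^A,0)$. We say that its fibres are obtained by \emph{smoothing corners}. In type A it is the versal deformation of the pair, and its general fibre is $\bP^2$ because $K^2=9$.

\subsection{The anticanonical curve}

\begin{lem}\label{lem-C}
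Let $(X,C)$ be an anticanonical pair with $X$ a degenerate plane. If $C$ is smooth, then $X$ is $\bP^2$ or an elliptic cone. Otherwise $C$ is a cycle of rational curves, $X$ is Gorenstein away from its nodes, and at a node
$$X=(xy=0)\ \text{ or }\ (xy=w^{kr})\subset\tfrac1r(a,-a,1),\qquad C=(w=0),$$
with $(a,r)=1$. Moreover $R/wR\cong R(\Sigma,\emptyset)/(w)$ for a set $\Sigma$ whose denominators are the indices $r$ at the nodes.
\end{lem}
\begin{proof}
On the canonical covering of a point of $C$, the curve $(w=0)$ is Cartier, and it is smooth or nodal by adjunction. The group $\mu_r$ acts freely in codimension $1$. It fixes a generator of the dualising sheaf of this curve, since $K_X+C\sim0$. So $r=1$ at a smooth point, and at a node the branches are preserved. By Lemma~\ref{lem-ring} the pair deforms to a plane with a smooth cubic. The node therefore has an equivariant smoothing, so the weights on its branches are opposite. This gives the local forms.

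The curve $C$ is connected with trivial dualising sheaf. If it is smooth, then $X$ is smooth along an ample curve, so it is normal and Gorenstein, and we apply \cite[Proposition~6.2, Theorem~8.5]{Ha}.

Otherwise $R/wR$ is the section ring of the normal bundle, of degree $9$, on a cycle of orbifold lines. On a component of the normalisation this bundle is given by a $\bQ$-divisor $-\xi[0]+\xi'[\infty]$. Its section ring is spanned by the lattice points of the cone over $\{1\}\times[\xi,\xi']$. The interval is defined up to integer translation, and the denominators of its ends are the indices. Since the weights at a node are opposite, the two coefficients there add up to an integer. So we can translate the intervals to abut, and they then fill $\bR/9\bZ$. The glueing constants are absorbed by the tori of the cones.
\end{proof}

\section{Deformations of cones}\label{cones}

We construct an equivariant deformation space of a cone and find coordinates on it.

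The \emph{cone} of an anticanonical pair with ring $R$ is the pair with ring $(R/wR)[w]$. Let $\bG_m$ act on it through the grading of $R/wR$, fixing $w$. It is the special fibre of the equivariant family
\begin{equation}\label{eq-rees}
R\otimes_{\bC[w]}\bC[\lambda,w],\qquad w\mapsto\lambda w .
\end{equation}

Let $(X_0,C_0)$ be either $X(\cF_e,\emptyset)$ or an elliptic cone of degree $9$. The identity component $T$ of its automorphism group is $\bG_m^n$ or $\bG_m$. We apply the slice theorem of Alper, Hall and Rydh \cite[Theorems~1.1, 1.2]{AHR} to $\cN$. It gives an affine $T$-scheme $V'$ of finite type, a fixed point $0\in V'$, and an affine \'etale morphism $[V'/T]\to\cN$, such that the fibre at $0$ is $(X_0,C_0)$ with its $T$-action. Let $V\subset V'$ be the reduced closure of the locus where the surface is $\bP^2$. By \emph{shrinking} we mean base change to a connected \'etale neighbourhood of the image of $0$ in $U=V'/\!/T$. We shrink freely.

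The weight spaces of $\cO(V')$ are finite over $\cO(U)$. By Nakayama's lemma, we may therefore assume that $\cO(V')$ is generated over $\cO(U)$ by any given eigenfunctions whose differentials span the cotangent space at $0$. A first order deformation of the cone is a sum of terms $w^k\psi$, with $k\ge0$ and $\psi$ a deformation of $R/wR$ of degree $-k$. So $\bG_m$ gives a non-negative grading of $\cO(V')$, which we call the degree. Let $\pi\colon V'\to S$ be the retraction onto the fixed locus of $\bG_m$. The fibres over $S$ are cones.

\begin{lem}\label{lem-lift}
\begin{enumerate}
\item Let a subtorus $T'\subset T$ act on an affine variety $Z$. Suppose that a one-parameter subgroup of $T'$ grades $\cO(Z)$ non-negatively, with fixed locus $Z_0$. Given an equivariant family of anticanonical pairs over $Z$, any equivariant map $Z_0\to V'$ inducing its restriction extends uniquely to an equivariant map $Z\to V'$ inducing the family.
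\item For $s\in S$, the points of $\pi^{-1}(s)$ correspond to the isomorphism classes of anticanonical pairs equipped with an identification of their cone with the fibre at $s$.
\item If the curve at $s$ is smooth, the planes in $\pi^{-1}(s)$ form nine $\bG_m$-orbits.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The pullback $Z'\to Z$ of $[V'/T]\to\cN$ is affine and \'etale, and we are given an equivariant section over $Z_0$. It extends uniquely, hence equivariantly, to the formal neighbourhood of $Z_0$. Eigenvectors in the completion of $\cO(Z)$ lie in $\cO(Z)$, so the section extends to $Z$. It gives an equivariant $T$-torsor on $Z$ with a map to $V'$. The trivialisation of this torsor on $Z_0$ extends uniquely, by the graded Nakayama lemma.

(2) By (1), these points correspond to equivariant families over $\bA^1_\lambda$ with the given special fibre. The ring of such a family is free over $\bC[\lambda,w]$ on elements whose weight equals their degree. Its structure constants are then polynomials in $\lambda w$, so it has the form \eqref{eq-rees} for a unique $R$.

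(3) A plane embedding of the curve with prescribed normal bundle is given by a cube root of that bundle, and there are nine of these.
\end{proof}

The smoothings of elliptic cones are well known \cite{Pi,Me}. We need the following form of the result.

\begin{prop}\label{prop-elliptic}
If $X_0$ is an elliptic cone, then near $0$ the scheme $V$ is the product of a smooth curve and the union of the coordinate axes in $\bA^9$.
\end{prop}
\begin{proof}
Here $S=U$ is a smooth curve, and we may assume that the nine cube roots are defined over it. By Lemma~\ref{lem-lift} they give nine finite maps $S\times\bA^1\to V$ whose images cover $V$. It is enough to show that the nine tangent vectors along $\bA^1$ at $0$ are linearly independent.

Each is non-zero. For otherwise the normal sequence of a cubic $C\subset\bP^2$ would split, and the ample bundle $T_{\bP^2}|_C$ would have a trivial quotient. The theta group of the normal bundle permutes the nine lines, and its centre $\bG_m$ acts on their span with weight $\pm1$. Any such representation has dimension divisible by $9$.
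\end{proof}

From now on $X_0=X(\cF_e,\emptyset)$. Lift the $x_i$ to eigenvectors in the ring of the family over $V'$. After shrinking, the monomials $w^kx_i^ax_{i+1}^b$ form a basis in degrees at most $2e$. For $0\le k\le b_i$, define $t_{i,k}\in\cO(V')$ to be the coefficient of $x_i^{b_i-k}w^{kr_i}$ in $x_{i-1}x_{i+1}$. It has weight $\wt B_i+k\delta_i$ and degree $kr_i$. Put $t_i=t_{i,0}$, $s_i=t_{i,1}$ and $q=\prod t_i^{r_i}$.

\begin{lem}\label{lem-coord}
After shrinking, the $t_{i,k}$ generate $\cO(V')$ over $\cO(U)$. The map $q\colon U\to\bA^1$ is \'etale with a single zero, and $S=\bA^n\times_{\bA^1}U$ with coordinates $t_i$. The curve $C$ is smooth where $q\ne0$.
\end{lem}
\begin{proof}
We recall the first order deformations of $R^0$ (cf.\ \cite{AC}). Let $\psi$ be a homomorphism from the defining ideal to $R^0$, of multidegree $a-b$, where $a,b\in\bN^n$ have disjoint supports. If $\psi(x_ix_j)\ne0$, then $b$ is $\delta_i$, $\delta_j$ or $\delta_i+\delta_j$.

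If $b=\delta_i$, then $\psi(x_ix_l)=\lambda_lx^ax_l$, and $\psi$ kills the other generators. The indices $l\ne i,i\pm1$ with $x^ax_l\ne0$ form an interval. The relation $x_{l+1}\psi(x_ix_l)=x_l\psi(x_ix_{l+1})$ shows that $\lambda_l$ is constant on it. So $\psi$ is a multiple of $x^a\partial/\partial x_i$ and is trivial.

If $b=\delta_i+\delta_j$, then $\psi$ kills all generators except $x_ix_j$. The relations say that $x_lx^a=0$ for each $l\ne i,j$ which is not adjacent to both $i$ and $j$. Hence $\{i,j\}=\{l-1,l+1\}$ and $x^a=x_l^m$ with $m\ge1$.

Thus the deformations $x_{i-1}x_{i+1}=\varepsilon x_i^{b_i-k}w^{kr_i}$, $0\le k<b_i$, form a basis of the tangent space of $V'$, and the corresponding $dt_{i,k}$ are the dual basis. This proves the first claim.

The scheme $S$ is versal for deformations of the nodal orbifold curve with its line bundle. These are unobstructed, and the general one is smooth. So $(t_i)\colon S\to\bA^n$ is \'etale at $0$. The invariants on $\bA^n$ are $\bC[q]$ by Lemma~\ref{lem-wt}, and Luna's fundamental lemma gives the claims on $U$ and $S$. The last claim follows because the fibres of $S\to U$ with $q\ne0$ are single orbits.
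\end{proof}

\begin{lem}\label{lem-typeC}
Let $(\Sigma,A)$ be of type C.
\begin{enumerate}
\item There is a one-parameter subgroup $\phi$ of $T$ whose weights are as follows: zero on $t_i$ for $i\notin\Sigma\cup A$ and on $s_\alpha$ for $\alpha\in A$; negative on $t_\alpha$ for $\alpha\in A$; non-negative on $t_i$ for $i\in\Sigma$; and positive on all other $t_{i,k}$.
\item There is a point of $V'$ with fibre $X(\Sigma,A)$ whose non-zero coordinates are exactly the $t_i$, $i\notin\Sigma\cup A$, and the $s_\alpha$, $\alpha\in A$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) On each sector take the linear function which agrees with $\deg$ on the two boundary rays, and let $\phi_i$ be its value at $\bar v_i$. Then $\phi_i\ge r_i$, since $\deg$ is convex. The weight of $t_{i,k}$ is $\phi_{i-1}+\phi_{i+1}-(b_i-k)\phi_i$. It equals $k\phi_i$ for $i\notin\Sigma\cup A$ and $(k-1)\phi_i$ for $i\in A$, and it is at least $kr_i$ for $i\in\Sigma$. Now clear denominators.

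(2) By Lemma~\ref{lem-lift}, the family \eqref{eq-mumford} is induced by an equivariant map from the affine space $Z(\Sigma,A)$ to $V'$. Each listed coordinate pulls back to a multiple of the coordinate of the same weight. The multiple is non-zero, by \eqref{eq-mumford} and the first order calculation above, since $\bar b_i\ge1$. As $\phi$ acts trivially on $Z(\Sigma,A)$, the coordinates of non-zero $\phi$-weight pull back to zero. So does $t_i$ for $i\in\Sigma$. For otherwise, by degrees, $\wt B_i$ would be a non-negative combination of the other $\wt B_l$, contrary to Lemma~\ref{lem-wt}. Take the image of the point $y=1$.
\end{proof}

Take $A=\emptyset$. The points of $S$ at which $t_i$ vanishes exactly for $i\in\Sigma$ form one orbit, so their fibre is $X(\Sigma,\emptyset)$. With Lemmas~\ref{lem-C} and~\ref{lem-lift}(2) this gives the following.

\begin{cor}\label{cor-occur}
At any point of $V'$, the curve $C$ has one node, of index $r_i$, for each vanishing coordinate $t_i$. Let $(X,C)$ be an anticanonical pair with $C$ singular, where $X$ is a degenerate plane whose points have index at most $e$. Then $(X,C)$ is the fibre at a point of $V$ with $q=0$.
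\end{cor}

\section{The smoothing components}\label{components}

We now identify $V$ with the model of Section~\ref{model}.

\begin{thm}\label{thm-V}
After shrinking, and after multiplying the $s_i$ by units on $U$, the functions $t_i$ and $s_{\alpha+j}$ define an isomorphism $V\cong W_e\times_{\bA^1}U$.
\end{thm}

\begin{proof}
\emph{Step 1: the toric points.} Let $\tau\subset\cE_e$ be an exceptional triple. By Lemma~\ref{lem-lift}, the family \eqref{eq-mumford} is induced by an equivariant map $Z(\emptyset,\tau)\to V'$. Let $v_\tau$ be the image of the point $y=1$. The map $\bZ^n\to\bZ^2$, $\delta_i\mapsto\bar v_i$, kills the weights of the base. It follows that $z^{\bar v_i}$ is, up to scalars, the only eigenvector of weight $\delta_i$ and degree $r_i$. So it is the pullback of $x_i$. By \eqref{eq-mumford}, the non-zero coordinates of $v_\tau$ are exactly the $t_i$, $i\notin\tau$, and the $s_\alpha$, $\alpha\in\tau$.

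The corner deformation is versal for the fibre at $v_\tau$. Hence $V'$ is smooth at $v_\tau$ and equals $V$ there. Also the locus where the three $t_\alpha$, $\alpha\in\tau$, vanish has codimension $3$ at $v_\tau$, because it is the locus where all three nodes persist. The same statements hold after translating all fractions by $j$.

\emph{Step 2: the components.} Let $V^j$ be the irreducible component of $V$ through the point of the triple $\{0,3,6\}+j$. Let $\zeta\in\mu_9\subset T$ act on $x_i$ by $\zeta^{p_i}$. It acts on $t_{i,k}$ by $\zeta^{kp_i}$, so it acts trivially on $S$. The subgroup $\mu_3$ fixes $v_{\{0,3,6\}}$. It acts trivially on the tangent space there, since it does so along the $T$-orbit and on the three corner parameters, which have the weights of the $t_\alpha$. So $\mu_3$ acts trivially on $V^0$. By Lemma~\ref{lem-curves}(1), $s_{\alpha+1}$ and $s_{\alpha+2}$ therefore vanish on $V^0$ for all $\alpha\in\cE_e$. The same holds after translation. In particular $V^0,V^1,V^2$ are distinct.

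Plane cubics have one modulus, so each component of $V$ has dimension $n+1$. By Lemma~\ref{lem-lift}(3), each dominates $S$, and the degrees over $\bC(S)$ of their fields of $\bG_m$-invariants add up to $9$. On $V^0$ the function $s_3/s_0$ is $\bG_m$-invariant, and $\mu_9$ acts on it by a character of order $3$. So it has degree at least $3$ over $\bC(S)$, and similarly for $V^1$ and $V^2$. We conclude that
$$V=V^0\cup V^1\cup V^2,\qquad \bC(V^0)^{\bG_m}=\bC(S)(s_3/s_0).$$
Every $v_\tau$ lies on $V^0$, since $s_\alpha(v_\tau)\ne0$ for $\alpha\in\tau$.

\emph{Step 3: the lattice.} Let $M$ be the group of non-zero rational $T$-eigenfunctions on $V^0$, modulo units of $\cO_{U,0}$. The function $s_0$ has degree $1$. By Step~2 and the action of $\mu_9$, every eigenfunction has the form $s_0^k(s_3/s_0)^mg$, with $0\le m\le2$ and $g$ an eigenfunction on $S$. Hence $M$ is generated by the $t_i$, $s_0$ and $s_3$, and the kernel of the weight map $M\to\bZ^n$ is generated by $q$. In particular $M$ is torsion free.

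Fix $\tau$ and take $A=\tau$. The group $\Pic Y$ is generated by the $\bar B_i$ and the $B_\alpha$, $\alpha\in\tau$, subject to the toric relations $\sum\langle m,\bar v_i\rangle\bar B_i=0$. Such a relation gives a Laurent monomial in the $t_i$, $i\notin\tau$, and the $s_\alpha$, $\alpha\in\tau$. This monomial is $T$-invariant and is invertible at $v_\tau$, so it is a unit of $\cO_{U,0}$. We obtain a homomorphism
$$\iota\colon\Pic Y\to M,\qquad B_i\mapsto t_i,\qquad B_\alpha+E_\alpha\mapsto s_\alpha\quad(\alpha\in\tau).$$
Two triples with a common element give the same homomorphism, because the $B_i$ and one $E_\alpha$ span $\Pic Y\otimes\bQ$. Passing to parents connects any triple to $\{0,3,6\}$. So $\iota$ is independent of $\tau$, and it is surjective. It preserves weights and sends $F$ to $q$, so it is injective. We identify $M$ with $\Pic Y$.

\emph{Step 4: the monoid.} Let $\alpha\in\cE_e$ and choose $\tau\ni\alpha$. Let $\Gamma$ be a component of the divisor $(t_\alpha=0)$ through $v_\tau$. By Step~1, neither $s_\alpha$ nor any other $t_i$ vanishes on $\Gamma$. So the order of vanishing along $\Gamma$ is a positive multiple of $G\mapsto G\cdot E_\alpha$. Thus the class $G$ of any regular eigenfunction on $V^0$ satisfies $G\cdot E_\alpha\ge0$ for all $\alpha$.

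Suppose that $t_{i,k}$ is non-zero on $V^0$, with $k\ge1$, and let $G$ be its class. We claim that $G\in Q$. If $i\notin\cE_e$, then $G-B_i$ has weight $k\delta_i$ and is non-negative on each $E_\alpha$. By Lemma~\ref{lem-Q} it is nef and lies in $Q$. If $i=\alpha\in\cE_e$, then
$$G-(B_\alpha+E_\alpha)=(k-1)E_\alpha+cF$$
for some $c\in\bZ$. The inequality $G\cdot E_\alpha\ge0$ gives $cr_\alpha\ge k-1$. So the right hand side is nef and lies in $Q$. This proves the claim.

\emph{Step 5: conclusion.} After extracting roots of units on $U$, we can lift $\iota$ to a homomorphism $\Pic Y\to\bC(V^0)^\times$ sending $B_i$ to $t_i$. Rescale the $s_\alpha$ to agree with it. By Step~4 and Lemma~\ref{lem-coord}, the map
$$\bC[Q]\otimes_{\bC[q]}\cO(U)\to\cO(V^0)$$
is surjective after shrinking. It is injective because each non-zero weight space on the left is free of rank one over $\cO(U)$. The same applies to $V^1$ and $V^2$. So we obtain a surjective map $V\to W_e\times_{\bA^1}U$ which is an isomorphism on each component.

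For $k\ge1$, the restriction of $t_{i,k}$ to $V^j$ is an $\cO(U)$-multiple $m_j$ of a monomial involving some $s_{\alpha+j}$. The function $m_j$ vanishes on the other two components, so $t_{i,k}=m_0+m_1+m_2$ on $V$. Hence the map is a closed immersion. As the target is reduced, it is an isomorphism.
\end{proof}

\section{The degenerate surfaces}\label{surfaces}

We classify the degenerate planes by listing the orbits of $T$ on $V^0$.

\begin{thm}\label{thm-class}
The degenerate planes are precisely the elliptic cones of degree $9$ and the surfaces obtained from some $X(\Sigma,A)$, with $(\Sigma,A)$ admissible, by smoothing a possibly empty set of corners.
\end{thm}

For $\Sigma\neq\emptyset$ and $A'\subset A$, let $O(\Sigma,A,A')\subset V^0$ be the set of points whose non-zero coordinates on $W^0$ are exactly
\begin{equation}\label{eq-orbit}
t_i\ \ (i\notin\Sigma\cup A),\qquad s_\alpha\ \ (\alpha\in A),\qquad t_\alpha\ \ (\alpha\in A').
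\end{equation}

\begin{lem}\label{lem-orbits}
Let $v\in V^0$ with $q(v)=0$. The points of $V^0$ with the same non-zero coordinates on $W^0$ as $v$ form one $T$-orbit. Either its closure contains some $v_\tau$, or it has the form $O(\Sigma,A,A')$, where
$$\Sigma=\{i\mid N\cdot B_i>0\}\ne\emptyset,\qquad A=\{\alpha\in\cE_e\setminus\Sigma\mid N\cdot E_\alpha=0\}$$
for a nef $\bQ$-divisor $N$ on $Y$. In the second case $(\Sigma,A)$ is admissible, provided that no two elements of $\Sigma$ are adjacent in $\cF_e$.
\end{lem}
\begin{proof}
The monomials which are non-zero at $v$ form a face $Q\cap L^\perp$, where $L$ is non-negative on $Q$ and $L\cdot F>0$. The map $\wt$ is injective on $L^\perp$, which gives the first claim.

By Lemma~\ref{lem-Q} and duality, $L$ is the sum of a nef class and a non-negative combination of the $E_\alpha$. So its Zariski decomposition has the form
$$L=N+\sum_{\alpha\in A_0}a_\alpha E_\alpha,\qquad a_\alpha>0,$$
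where these curves are disjoint and orthogonal to $N$. If $N=0$, choose a triple $\tau\supset A_0$. Then our face contains the face of $v_\tau$, and we are in the first case.

Suppose $N\ne0$. If $N$ were a multiple of $F$, then $A_0=\emptyset$ and $L\cdot F=0$. So $\Sigma\ne\emptyset$. Let $\alpha\in A$. If $E_\alpha$ met another curve $E_\beta$ orthogonal to $N$, then $E_\alpha+E_\beta$ would be nef, and hence proportional to $N$ by the Hodge index theorem. This contradicts $N\cdot B_\alpha=0$. Thus $A$ lies in a triple, and $L\cdot(B_\alpha+E_\alpha)=0$ exactly for $\alpha\in A$. Also $L\cdot B_i=0$ exactly for $i\notin\Sigma\cup A_0$. Hence $v\in O(\Sigma,A,A\setminus A_0)$.

If $N^2>0$, then $(\Sigma,A)$ is of type C by the Hodge index theorem. If $N^2=0$ then, as $K_Y\cdot N<0$, the class $N$ is a multiple of the fibre $f$ of a ruling. Since $f\cdot B=2$, the number $m=|\Sigma|$ is $1$ or $2$. The rest of $B$ consists of $m$ non-empty chains, lying in distinct fibres. The other components of singular fibres are curves $E_\alpha$, and two of these which meet form a whole fibre. Contract the curves of $A$, and one component of each singular fibre containing no chain. The chains become whole fibres and all other fibres become smooth. The Picard number is now $n+2-2m$, so we have contracted $2m-1$ curves.

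If $m=2$, these curves form a triple $\tau$, and $(\Sigma,A)$ is of type B. If $m=1$, apply \eqref{eq-dist} to $f$ and the contracted curve $E_\alpha$. We find $x(9-x)=9/r_\alpha^2$ with $x\in\bQ$. This is impossible, since $9r_\alpha^2-4$ is not a square.
\end{proof}

\begin{lem}\label{lem-fibres}
Let $(\Sigma,A)$ be of type B or C. The corner deformation of $X(\Sigma,A)$ is induced by a map from $(\bA^A,0)$ to the union of the sets $O(\Sigma,A,A')$, and its image meets each of them.
\end{lem}
\begin{proof}
Suppose the type is C. The curves $B_i$, $i\notin\Sigma$, and $E_\alpha$, $\alpha\in A$, can be contracted to give a projective surface with cyclic quotient singularities. Let $N$ be the pullback of an ample divisor. The face defined by $N+\sum_{\alpha\in A\setminus A'}E_\alpha$ shows that $O(\Sigma,A,A')$ is non-empty.

The coordinates \eqref{eq-orbit} have non-positive weight for the subgroup $\phi$ of Lemma~\ref{lem-typeC}. So all other $t_{i,k}$ vanish on $O(\Sigma,A,A')$, by Theorem~\ref{thm-V}. The $T$-weights of the coordinates \eqref{eq-orbit} are linearly independent, by negative definiteness. Hence $O(\Sigma,A,A')$ contains every point of $V'$ whose non-zero coordinates are exactly \eqref{eq-orbit}.

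The corner deformation is $\phi$-equivariant and its parameters have negative weights, so it extends over $\bA^A$. By Lemma~\ref{lem-lift} it is induced by a $\phi$-equivariant map which sends $0$ to the point of Lemma~\ref{lem-typeC}(2). Coordinates of positive weight pull back to zero, and those of weight zero to constants. So the image lies in the required union.

Suppose the type is B. By Step~1 of Theorem~\ref{thm-V}, the image of $Z(\emptyset,\tau)$ contains a point $v\in O(\Sigma,A,\emptyset)$ with fibre $X(\Sigma,A)$. This surface has unobstructed deformations \cite[Theorem~9.1]{Ha}, so $V'=V^0$ near $v$. The corner deformation is induced by a map to $(V^0,v)$. Its fibres are non-normal, so each point of the image is in the second case of Lemma~\ref{lem-orbits}. The corresponding $N$ is orthogonal to the $\bar B_i$, $i\notin\Sigma$. It is therefore a multiple of the fibre of the ruling defined by $\Sigma$. Thus all these points give the same pair $(\Sigma,A)$ as $v$.

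In both cases, counting nodes as in Corollary~\ref{cor-occur} shows that the functions $t_\alpha$, $\alpha\in A$, vanish simultaneously only at $0\in\bA^A$. So they define a finite, hence surjective, map from the germ $(\bA^A,0)$ to itself. This gives the last claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-class}]
The listed surfaces are degenerate planes by Proposition~\ref{prop-elliptic}, Lemma~\ref{lem-fibres}, and the description of type A in Section~\ref{pairs}.

Conversely, let $X$ be a degenerate plane, and choose $C$ by Proposition~\ref{prop-compl}. By Lemma~\ref{lem-C} we may assume that $C$ is singular. Take $e$ to be at least twice the largest index of a point of $X$. By Corollary~\ref{cor-occur}, $(X,C)$ is the fibre at a point $v\in V$ with $q(v)=0$. No two adjacent $t_i$ vanish at $v$, since $r_i+r_{i+1}>e$. After translating the fractions we may assume $v\in V^0$. In the first case of Lemma~\ref{lem-orbits}, the pair is a small deformation of $X(\emptyset,\tau)$, so it is obtained by smoothing corners. In the second case we apply Lemma~\ref{lem-fibres}.
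\end{proof}

\section{The moduli space in the case $3\mid d$}\label{moduli}

We determine the surfaces which occur in a given degree, and deduce the local structure of $\cM_d$. Let $d=3e$ with $e\ge2$. Then a stable pair satisfies $D\sim-eK_X$ \cite[Remark~2.10]{Ha}.

\begin{thm}\label{thm-index}
A surface occurs in a stable pair of degree $3e$ if and only if it is a degenerate plane all of whose points have index at most $e$.
\end{thm}

In terms of Theorem~\ref{thm-class}, the condition is that $\Sigma$ and the unsmoothed corners lie in $\cF_e$.

\begin{proof}
Let $(X,D)$ be a stable pair and choose $C$ by Proposition~\ref{prop-compl}. Suppose a point has index $r>e$. In the coordinates of Lemma~\ref{lem-C}, with $0<a<r$, the divisor $D$ is defined by a function $g$ with the same $\mu_r$-weight as $w^e$. If the equation of $X$ is $xy=0$, then $g(0,0,w)$ vanishes to order at least $e$. If it is $xy=w^{kr}$, consider the toric valuation with values $a,kr-a,1$ on $x,y,w$. It has log discrepancy $1$. Its value on each monomial of $g$ is congruent to $e$ modulo $r$, and so is at least $e$. In both cases $(X,(\frac1e+\epsilon)D)$ is not slc, a contradiction.

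Conversely, let $X$ be a degenerate plane satisfying the bound. Choose $C$ as before, and let $D\in|eC|$ be general. The divisor $D$ extends to a smoothing of $X$, since $H^1(\cO_X(eC))=0$. Take a log resolution of the normalisation of $X$, the conductor, $C$ and the linear system. By Bertini's theorem, and since $\frac1e+\epsilon<1$, we need only check the finitely many divisors $\nu$ in the fixed part. Let $a(\nu)$ be the log discrepancy of $\nu$ with respect to $X$. Then
$$0<\nu(D)\le e\,\nu(C)\le e\,a(\nu),$$
and we must show that $\nu(D)<e\,a(\nu)$. We may assume $\nu(C)=a(\nu)$, so that the centre of $\nu$ is a component or a node of $C$. By Lemma~\ref{lem-C} there is $h\in R_r$, with $1\le r\le e$, which does not vanish on this centre. (If $C$ is singular, lift the monomial of a node lying on the centre. If $C$ is smooth, take $r=1$.) The section $hw^{e-r}$ gives $\nu(D)\le(e-r)\nu(C)$, as required.
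\end{proof}

We say that two stacks \emph{have the same singularities} if every point of either one lies in the image of a scheme with smooth morphisms to both.

\begin{thm}\label{thm-main}
For every $e\ge2$, the stack $\cM_{3e}$ and the variety $W_e$ have the same singularities.
\end{thm}
\begin{proof}
Let $\cP$ be the reduced closure of the point $[\bP^2]$ in the stack of slc surfaces with $-K_X$ ample. Let $\cP_e\subset\cP$ be the open substack where all indices are at most $e$. Deformations of a stable pair map smoothly to deformations of its surface \cite[Theorem~3.12]{Ha}, and taking closures commutes with smooth pullback. By \cite[Definition~4.1]{Ha} and Theorem~\ref{thm-index}, the map $\cM_{3e}\to\cP_e$ is therefore smooth and surjective.

Similarly $V\to\cP_e$ is smooth, by Lemma~\ref{lem-ring}. By Corollary~\ref{cor-occur}, its image contains every surface except possibly some elliptic cones. It does contain an elliptic cone, and all of these give the same singularity by Proposition~\ref{prop-elliptic}. So $\cM_{3e}$ and $V$ have the same singularities.

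By Theorem~\ref{thm-V}, $V$ is an \'etale neighbourhood of $0\in W_e$. It remains to see that every singularity of $W_e$ occurs near $0$. Choose $L\in\Pic Y\otimes\bQ$ with $L\cdot B_i=1$ for all $i$, and add a large multiple of $F$. This gives positive gradings of the three components which agree on the $t_i$. Hence a $\bG_m$-action contracts $W_e$ to $0$.
\end{proof}

\begin{cor}
For every $d\ge4$, the normalisation of $\cM_d$ has toric singularities; in particular they are rational and Cohen--Macaulay. If $3\mid d$, then $\cM_d$ is not normal, its normalisation has non-quotient singularities, and the largest number of components of a surface in $\cM_d$ is $9\sum_{k\le d/3}\varphi(k)$.
\end{cor}
\begin{proof}
If $3\nmid d$ the stack is smooth \cite[Theorem~7.2]{Ha}. If $3\mid d$, the first claim follows from Theorem~\ref{thm-main}, and there are nine branches along the locus of elliptic cones.

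Since $\cP_1$ is open in $\cP_e$, the singularities of $W_1$ occur on $\cM_d$. On $Y_1$, each $B_i$ and each pair $B_\alpha,E_\alpha$ is negative definite, so spans a face of the effective cone. Hence all twelve generators of $Q$ are extremal. As $\Pic Y_1$ has rank $10$, the cone is not simplicial. So the normalisation is not locally $\bQ$-factorial in the analytic topology, and its singularities are not all quotients.

The number of components is at most $n$ by Theorems~\ref{thm-class} and~\ref{thm-index}, with equality for $X(\cF_e,\emptyset)$.
\end{proof}

\section{Examples}\label{examples}

\subsection{Degree 6}
Here $\cF_2=\frac12\bZ/9\bZ$ and $\cE_2=\frac32\bZ/9\bZ$. The surface $X(\cF_2,\emptyset)$ is a cycle of $18$ copies of $\bP(1,1,2)$; compare \cite{AET}. The monoid $Q$ has $24$ generators, and $W_2$ has dimension $19=\dim\cM_6$.

The triples in $\cE_2$ give the triangles of $\bP^2$ and $\bP(1,1,4)$. Cutting the first parallel to an edge gives $\bP^2\cup\bF_1$, and cutting it through a vertex gives $\bP(1,1,2)\cup\bP(1,1,2)$. Cutting the second parallel to its long edge gives $\bP(1,1,4)\cup\bF_4$. Smoothing the singular corner of this surface gives $\bP^2\cup\bF_4$.

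\subsection{Points with many branches}
Let $k\ge3$ be odd. Take $A=\{0,3,6\}$, and cut the triangle of Section~\ref{model} along the rays through $(1,0)$, $(1,k)$ and $(-2,-k)$. The corresponding denominators are $1$, $k+1$ and $k$. So this surface, which has three components, occurs in every degree $3e\ge3(k+1)$.

Its face of $Q$ is generated by the $\bar B_i$, $i\notin\Sigma$. The three rays span a sublattice of index $k$ in $\bZ^2$, so the group generated by this face has index $k$ in its saturation. The normalisation of $W^0$ therefore has degree $k$ over the corresponding orbit, and $\cM_{3e}$ has $k$ branches there. Thus the number of branches of $\cM_d$ at a point is unbounded as $d$ grows.

\end{document}
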